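\documentclass[a4paper,11pt,reqno]{amsart}

\usepackage[T1]{fontenc}
\usepackage{amssymb}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand\aaa{\mathfrak a}
\newcommand\bb{\mathfrak b}
\newcommand\cc{\mathfrak c}
\newcommand\dd{\mathfrak d}
\newcommand\ee{\mathfrak e}
\newcommand\mm{\mathfrak m}
\newcommand\pp{\mathfrak p}
\newcommand\qq{\mathfrak q}
\newcommand\rr{\mathfrak r}
\newcommand\E{\mathbb E}
\newcommand\F{\mathbb F}
\newcommand\Q{\mathbb Q}
\newcommand\R{\mathbb R}
\newcommand\Z{\mathbb Z}
\newcommand\OO{\mathcal O}
\newcommand\PP{\mathcal P}
\newcommand\QQ{\mathcal Q}
\newcommand\EE{\mathcal E}
\newcommand\VV{\mathcal V}
\newcommand\BB{\mathcal B}
\newcommand\Lip{\operatorname{Lip}}
\newcommand\re{\operatorname{Re}}
\newcommand\eps{\varepsilon}

\begin{document}

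\title{The two-point Elliott conjecture over global fields}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Elliott's conjecture, in its corrected form, predicts that two bounded multiplicative functions are uncorrelated at a fixed shift unless both imitate characters. This was recently proved over $\Q$, and it is known over $\F_q(t)$ with logarithmic averaging. We prove it with ordinary averages over every global field, the obstructions being the Hecke characters. We also show that in every number field the largest prime ideal factors of $\alpha$ and $\alpha+h$ have asymptotically independent sizes.
\end{abstract}

\maketitle

\section*{Introduction}

The conjectures of Chowla and Elliott~\cite{El} express the belief that the factorizations of $m$ and $m+h$ are independent. For two points, and in the corrected form of Matom\"aki, Radziwi\l\l\ and Tao~\cite{MRT}, Elliott's conjecture says that $f(m)g(m+h)$ has mean zero if $f$ and $g$ are multiplicative functions bounded by $1$ and $f$ stays far from all twisted Dirichlet characters. Tao~\cite{Tao} proved this for logarithmic averages, and OpenAI~\cite{O1} recently proved it for ordinary averages. A stronger rate for the M\"obius function is in~\cite{Li}. The related problem of Erd\H os and Pomerance~\cite{EP} on the largest prime factors of $m$ and $m+1$ was solved in logarithmic density in~\cite{Te} and in natural density in~\cite{O2}. Here we prove the two-point Elliott conjecture, with ordinary averages, over an arbitrary global field, and we solve the Erd\H os--Pomerance problem over an arbitrary number field.

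Much less has been known away from $\Q$. Over $\F_q[t]$, Klurman, Mangerel and Ter\"av\"ainen~\cite{KMT} proved the logarithmically averaged statement, and Sawin and Shusterman~\cite{SS} treated the M\"obius function when $q$ is large in terms of the characteristic. Over number fields there are mean value theorems for one function, such as~\cite{DLMS}, and Ku\'s~\cite{Ku} has a theorem on thin annular sectors in $\Z[i]$. We are not aware of a published proof of even the logarithmically averaged conjecture over a number field other than~$\Q$.

The proof has two parts. The first is a version for ideal lattices of the short exponential sum estimate of~\cite{MRT}. It combines the iteration of Matom\"aki and Radziwi\l\l~\cite{MR}, carried out over all Hecke characters, with the methods of Hal\'asz~\cite{Ha} and K\'atai~\cite{Ka}. The second is an expansion property of a divisibility graph. Such graphs, and their study by closed walks after removing short coincidences, are due to Helfgott and Radziwi\l\l~\cite{HR}, and triangular systems of constraints were used by Pilatte~\cite{Pi}. From~\cite{O1} we take the idea of reaching a single scale by multiplying each prime by a weighted squarefree ``padding'' factor. We sort the resulting ideals by their position in a quotient of the idele class group, as Lagarias and Neshveyev~\cite{LN} sort prime ideals. The final Fourier argument follows~\cite{Tao}.

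The main new step is in the second part. We estimate the graph only against bounded functions, which allows us to replace the centred divisibility conditions by independent random signs before taking a trace. Primes that occur once in a walk then disappear, and vertices can be deleted without any sieve. What remains is a short argument about a random walk, which works in the same way in every global field.

\section{Main result}\label{s1}

Let $K$ be a global field. For a number field we write $n=[K:\Q]$, let $\OO$ be the ring of integers, and put $|x|=\max_v|x_v|$ on $K_\infty=\prod_{v|\infty}K_v$. For a function field we choose a place $\infty$, let $\OO$ be the ring of functions regular elsewhere, let $|\cdot|$ be the normalized absolute value of the completion $K_\infty$, and put $n=1$. In both cases fractional ideals are lattices in $K_\infty$ and $N(\alpha\OO)\le|\alpha|^n$. By an ideal we mean a nonzero integral ideal. A function $F$ on ideals is extended by zero to $(0)$ and to the nonintegral fractional ideals, and $F(\alpha):=F(\alpha\OO)$.

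For an ideal $\mm$ let $U_\mm\subset\hat\OO^*$ be the group of units congruent to $1$ modulo $\mm$, and put
$$
C_\mm:=\mathbb A_K^*/K^*U_\mm .
$$
A choice of uniformizers gives a homomorphism $\aaa\mapsto[\aaa]$ from fractional ideals to finite ideles. A \emph{Hecke character} modulo $\mm$ is a continuous unitary character $\chi$ of $C_\mm$, and we write $\chi(\aaa):=\chi([\aaa])$. An example is $N^{it}\colon\aaa\mapsto N\aaa^{it}$.

For a number field the restriction of $\chi$ to $K_\infty^*$ is $\prod_v(x_v/|x_v|)^{k_v}|x_v|^{it_v}$, with $k_v\in\{0,1\}$ at the real places, and we put $|\chi|:=1+\max_v(|k_v|+|t_v|)$. For a function field, $|\chi|$ is the least $T\ge1$ such that $\chi$ is trivial on $\{x\in K_\infty:|x-1|<1/T\}$. Finally, let
$$
D(f,\chi;X):=\sum_{N\pp\le X}\frac{1-\re f(\pp)\bar\chi(\pp)}{N\pp}.
$$

Below, $X$ tends to infinity along an arbitrary sequence, and all arithmetic functions may depend on $X$.

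\begin{theorem}\label{tmain1}
Let $f$ and $g$ be multiplicative functions on the ideals of $\OO$ with $|f|,|g|\le1$. Assume that for every ideal $\mm$ and every $A\ge1$
\begin{equation}\label{enp}
\inf\{D(f,\chi;X):\chi\in\hat C_\mm,\ |\chi|\le AX\}\to\infty .
\end{equation}
Fix $a_1,a_2,b_1,b_2\in\OO$ with $a_1a_2(a_1b_2-a_2b_1)\ne0$. Then
$$
\sum_{\alpha\in\OO\cap\BB}f(a_1\alpha+b_1)\,g(a_2\alpha+b_2)=o(X^n),
$$
uniformly over the balls $\BB\subset\{x\in K_\infty:|x|\le X\}$.
\end{theorem}

For $K=\Q$ and fixed $f$, condition \eqref{enp} is that of~\cite{MRT}. For $\OO=\F_q[t]$ it is that of~\cite{KMT}, and the monic polynomials of a given degree form a ball.

Write $P^+(\alpha)$ for the largest norm of a prime ideal dividing $\alpha$, and $\rho$ for Dickman's function.

\begin{theorem}\label{tmain2}
Let $K$ be a number field, $0\ne h\in\OO$ and $u,v>0$. Among the $\alpha\in\OO$ with $|\alpha|\le X$, the proportion satisfying
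$$
P^+(\alpha)\le X^{n/u}\ \ \text{and}\ \ P^+(\alpha+h)\le X^{n/v}
$$
tends to $\rho(u)\rho(v)$. In particular, the proportion satisfying $P^+(\alpha)<P^+(\alpha+h)$ tends to $1/2$.
\end{theorem}

Both theorems are cases of one statement, which needs multiplicativity only at small primes. Let $F$ and $f$ be functions on ideals bounded by $1$, with $f$ multiplicative. Call $(F,f)$ \emph{admissible} if there is a constant $w_0$ such that
$$
F(\dd\aaa)=f(\dd)F(\aaa)
$$
whenever $\dd$ is prime to $\aaa$ and all its prime factors have norm in $(w_0,X^{1/w_0}]$. Call an admissible pair \emph{aperiodic} if one of the following holds:
\begin{enumerate}
\item[(a)] $f$ satisfies \eqref{enp} for all $\mm$ and $A$;
\item[(b)] $K$ is a number field, $f=1$, and $\sum_{N\aaa\le BX^n}F(\ee\aaa)=o(X^n)$ for every ideal $\ee$ and every $B>0$.
\end{enumerate}
Both properties survive the restriction of $F$ to the ideals having a prescribed greatest common divisor with a fixed ideal. In case (b) this follows by inclusion and exclusion.

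Let $\Lip(Y,H)$ be the set of functions on $K_\infty$ that are bounded by $1$, vanish for $|x|>Y$, and have Lipschitz constant at most $1/H$.

\begin{theorem}\label{tmain3}
Let $(F,f)$ and $(G,g)$ be admissible, with $(F,f)$ aperiodic. Fix an ideal $\mm$, elements $\beta_0,h\in\OO$ with $h\ne0$, and $B\ge1$. Then, uniformly in $\Phi\in\Lip(BX,X/B)$,
$$
\sum_{\beta\in\beta_0+\mm}F(\beta)G(\beta+h)\Phi(\beta)=o(X^n).
$$
\end{theorem}

Sections~\ref{s2}--\ref{s5} prove Theorem~\ref{tmain3} for number fields. Sections~\ref{s2} and~\ref{s3} contain the exponential sum estimate, Section~\ref{s4} treats the graph, and Section~\ref{s5} combines them. The changes needed for function fields are in Section~\ref{sf}, and Section~\ref{sr} contains remarks. First we deduce the other two theorems.

\begin{proof}[Proof of Theorems~\ref{tmain1} and~\ref{tmain2}]
Since $B$ is arbitrary, we may replace $\Phi$ by the indicator of a ball in $\{|x|\le X\}$, or of its image under a fixed invertible affine map. Indeed, for large $B$ such an indicator agrees with an element of $\Lip(BX,X/B)$ at all but $O(X^n/B)+o(X^n)$ points of $\OO$.

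For Theorem~\ref{tmain1} take $F(\aaa)=f(a_2^{-1}\aaa)$, $G(\aaa)=g(a_1^{-1}\aaa)$, $\mm=a_1a_2\OO$, $h=a_1b_2-a_2b_1$ and $\beta=a_2(a_1\alpha+b_1)$.

For Theorem~\ref{tmain2} let $S_u$ be the indicator of the ideals with no prime factor of norm greater than $X^{n/u}$. By~\cite{Fr}, the mean of $S_u$ over $N\aaa\le BX^n$ tends to $\rho(u)$, so $(S_u-\rho(u),1)$ satisfies (b). Taking $G=1$ shows that the mean of $S_u(\alpha)$ over $|\alpha|\le X$ tends to $\rho(u)$. Taking $G=S_v$ then gives the first assertion. The second follows because $\rho$ is continuous.
\end{proof}

\section{Mean squares over Hecke characters}\label{s2}

Until Section~\ref{sf}, $K$ is a number field. In this section $\mm$ is fixed, and $d\chi$ is the Haar measure on $\hat C_\mm$ that equals $dt$ on each coset $\{\chi N^{it}\}$.

The map $K_\infty^*\to C_\mm$ is a local isomorphism with finite cokernel, and its kernel is a subgroup of $\OO^*$. The following is immediate from the definition of $C_\mm$. If $\gamma\in K_\infty^*$, then
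\begin{equation}\label{egamma}
[\aaa]=\gamma^{-1}[\aaa']\ \text{in}\ C_\mm\quad\Longrightarrow\quad\gamma\in K^*\ \text{and}\ \aaa=\gamma\aaa',
\end{equation}
and moreover $\gamma\equiv1\bmod\mm$ when $\aaa$ and $\aaa'$ are prime to $\mm$. For $m\in K^*$, write the finite part of the principal idele $m$ as $\langle m\rangle[m\OO]$, with $\langle m\rangle\in\hat\OO^*$. Then for any fractional ideal $\cc$
\begin{equation}\label{eclass}
[m\cc^{-1}]=([\cc]\,m_\infty\langle m\rangle)^{-1}\ \ \text{in}\ C_\mm .
\end{equation}

We use the ideal theorem and the prime ideal theorem freely, as well as the following facts about $L(s,\chi)=\sum_\aaa\chi(\aaa)N\aaa^{-s}$; see~\cite[Chapter~5]{IK}. This function is holomorphic for $\re s\ge1/2$, except for a simple pole at $1+it$ when $\chi=N^{it}$. It has no zeros on $\re s=1$. It satisfies the convexity bound $L(\frac12+it,\chi)\ll(|\chi|+|t|)^{n/3}$, and
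\begin{equation}\label{emertens}
\re\sum_{N\pp\le x}\frac{\chi(\pp)}{N\pp}=\log\Big|L\Big(1+\frac1{\log x},\chi\Big)\Big|+O(1).
\end{equation}

\begin{lemma}\label{lmv}
For $T,M\ge1$ and any coefficients $a(\aaa)$,
$$
\int_{|\chi|\le T}\Big|\sum_{N\aaa\le M}a(\aaa)\bar\chi(\aaa)\Big|^2d\chi\ll(T^n+M)\sum_\aaa|a(\aaa)|^2 .
$$
\end{lemma}

\begin{proof}
Let $\mathcal U\subset C_\mm$ be the image of $\{|x-1|<c/T\}$, with $c$ small. It has measure $\asymp T^{-n}$, and $|\int_{\mathcal U}\chi|\gg T^{-n}$ for $|\chi|\le T$. Apply Plancherel's theorem to $\sum a(\aaa)1_{[\aaa]\mathcal U}$. It bounds the integral by $O(T^nk\sum|a(\aaa)|^2)$, provided each set $[\aaa]\mathcal U$ meets at most $k$ of these sets.

If $[\aaa]\mathcal U$ meets $[\aaa']\mathcal U$, then by \eqref{egamma} we have $\aaa'=\gamma\aaa$ with $\gamma\in\aaa^{-1}$ and $|\gamma-1|\ll1/T$. Distinct points of $\aaa^{-1}$ are at least $M^{-1/n}$ apart, so $k\ll1+M/T^n$.
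\end{proof}

The next lemma is needed for case (b).

\begin{lemma}\label{lweyl}
If $\chi$ depends on $X$, with $|\chi|\to\infty$ and $|\chi|\ll X$, then $D(1,\chi;X)\to\infty$.
\end{lemma}

\begin{proof}
Put $T=|\chi|$. By \eqref{emertens} we need $L(1+1/\log X,\chi)=o(\log X)$. By partial summation it is enough to prove, for each $\eps>0$, that $\sum_{N\aaa\le Y^n}\chi(\aaa)=o(Y^n)$ whenever $Y\ge T^\eps$.

The ideals of one class with norm at most $Y^n$ are the $m\cc^{-1}$ with $m\in\cc\cap Y\Omega$, where $\Omega$ is a bounded set with null boundary. The coset $\langle m\rangle U_\mm$ is constant on residue classes modulo $\mm^k\cc$, apart from a proportion of them that tends to zero with $1/k$. By \eqref{eclass} it therefore suffices to find cancellation in $\chi(m_\infty)$ over the points of a fixed lattice coset in $Y\Omega$.

Locally $\chi(Yx)$ is a constant times $\exp(iT\re\sum_vc_v\log x_v)$, where $\max_v|c_v|\asymp1$ and $c_v$ is real at the real places. Passing to a subsequence, we may assume that $(c_v)$ converges and that $Y^{r-3/2}<T\le Y^{r-1/2}$ for a fixed integer $r\ge1$. Fix a nonzero vector $e$ of the lattice. For the limiting $c_v$, the function $\re\sum_vc_v(e_v/x_v)^r$ is a nonzero rational function on $K_\infty$. So up to a set of small measure, $\Omega$ is a finite union of boxes on which this function and all the $x_v$ are bounded away from zero.

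In the dilate of such a box, the phase along each progression $m+\Z e$ has $r$th derivative of size $\asymp TY^{-r}$. For $r=1$ the first derivative test bounds the sum along the progression by $O(Y/T)$. For $r\ge2$ we have $Y^{-3/2}<TY^{-r}\le Y^{-1/2}$, and van der Corput's test~\cite[Theorems~5.9 and~5.13]{Ti} gives $O(Y^{1-c})$ with $c=c(r)>0$.
\end{proof}

For the rest of the section $(F,f)$ is admissible and aperiodic, and $V$ is a fixed Lipschitz function with compact support in $(0,\infty)$. For fixed $B\ge1$ put $Y=BX$, $M=Y^n$ and
$$
\hat F(\chi):=\sum_\aaa\frac{F(\aaa)\bar\chi(\aaa)}{N\aaa}V\Big(\frac{N\aaa}M\Big).
$$

\begin{lemma}\label{lsparse}
If $\EE\subset\{|\chi|\le Y\}$ has measure at most $M^{1/10}$, then $\int_\EE|\hat F|^2d\chi=o(1)$.
\end{lemma}

\begin{proof}
Fix a small $\eta>0$ and a large $A$, and put $z=M^\eta$. Consider first those $\chi\in\EE$ for which $D(f,\chi N^{it};X)\le A$ for some $|t|\le A$. In case (a) there are none for large $X$. In case (b) they lie in a fixed compact set by Lemma~\ref{lweyl}, so by \eqref{emertens} they have the form $N^{it}$ with $t$ bounded. On such characters $\hat F\to0$ uniformly, by (b) and partial summation. We may therefore remove them from $\EE$.

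Factor each ideal as $\aaa=\dd\bb$, where $\dd$ is composed of the primes with norm in $(w_0,z]$ and $\bb$ is free of them. With $\dd$ and $\bb$ so restricted, put
$$
Q_s(\chi)=\sum_{s<\log N\dd\le s+\eta}\frac{f(\dd)\bar\chi(\dd)}{N\dd},\qquad
R^*_s(\chi)=\sum_\bb\frac{F(\bb)\bar\chi(\bb)}{N\bb}V\Big(\frac{e^sN\bb}M\Big).
$$
Let $I=[-\eta,\frac1{100}\log M]$. The coefficients of $\hat F-\eta^{-1}\int_IQ_sR_s^*\,ds$ are supported on $N\aaa\asymp M$. They are $O(\eta/M)$ if $N\dd\le M^{1/100}$, and $O(1/M)$ otherwise. The second case occurs for $O(\eta M)$ ideals, because $\log N\dd$ has mean $O(\log z)$. By Lemma~\ref{lmv}, the square of this difference has integral $O(\eta)$ over $\EE$.

We will show that, for $s\in I$ and $\chi\in\EE$ respectively,
\begin{equation}\label{etwo}
\int_\EE|R_s^*|^2d\chi\ll(\log z)^{-2},\qquad
\int_\R|Q_s(\chi)|^2ds\ll_\eta A^{-1}\log z .
\end{equation}
The Cauchy--Schwarz inequality then gives $\int_\EE|\hat F|^2\le O(\eta)+O_\eta(1/A)$, which proves the lemma.

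For the first bound put $M'=Me^{-s}\ge M^{0.99}$. Take Selberg's upper bound sieve weights $\lambda_\ee$ for the primes with norm in $(w_0,z]$, so that $\sum|\lambda_\ee|\ll z^2$ and $\sum\lambda_\ee/N\ee\ll1/\log z$. Let $V_1\ge0$ be smooth, compactly supported in $(0,\infty)$, and at least $1$ on the support of $V$. Put $\varpi(\aaa)=V_1(N\aaa/M')\sum_{\ee|\aaa}\lambda_\ee$. Mellin inversion and a shift to the line $\re s=1/2$ give, for $|\chi|\ll Y$,
\begin{equation}\label{esieve}
\sum_\aaa\varpi(\aaa)\chi(\aaa)\ll\frac{M'}{(1+t^2)\log z}+z^2M'^{1/2}M^{1/3},
\end{equation}
where the first term is present only if $\chi=N^{it}$. For $\eta\le1/200$, the integral of the right side over any translate of $\EE$ is $O(M'/\log z)$. By Schur's test,
$$
\sum_\aaa\varpi(\aaa)\Big|\int_\EE\phi(\chi)\bar\chi(\aaa)\,d\chi\Big|^2\ll\frac{M'}{\log z}\|\phi\|_2^2\qquad(\phi\in L^2(\EE)).
$$
By \eqref{esieve} with $\chi=1$, the squares of the coefficients of $R^*_s$ sum to $O(1/(M'\log z))$. The first bound in \eqref{etwo} follows by duality.

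For the second bound, Plancherel's theorem gives $\int|Q_s|^2ds\ll\int|E(t)|^2(1+t^2)^{-1}dt$, where
$$
E(t)=\sum_\dd\frac{f(\dd)\bar\chi(\dd)}{N\dd^{1+it}}\ll\exp\Big(\re\sum_{N\pp\le z}\frac{f(\pp)\bar\chi(\pp)}{N\pp^{1+it}}\Big).
$$
Thus $E(t)\ll\log z$ for all $t$, and $E(t)\ll_\eta e^{-A}\log z$ for $|t|\le A$. Also
$$
|E(t)|^{3/2}\ll\Big|\prod_{N\pp\le z}\Big(1+\frac{3f(\pp)\bar\chi(\pp)}{4N\pp^{1+it}}\Big)\Big|^2 .
$$
The mean square of a Dirichlet polynomial on a unit interval is at most three times that of any coefficientwise majorant on $[-\frac12,\frac12]$; see~\cite[Chapter~7]{Mo}. So by \eqref{emertens} the integral of $|E|^{3/2}$ over any unit interval is
$$
\ll\int_{-1/2}^{1/2}\Big|L\Big(1+\frac1{\log z}+it,1\Big)\Big|^{3/2}dt\ll(\log z)^{1/2}.
$$
Estimating the remaining factor $|E|^{1/2}$ pointwise gives $\int|Q_s|^2ds\ll_\eta(e^{-A/2}+A^{-1})\log z$.
\end{proof}

\begin{proposition}\label{pms}
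For every $\eps>0$ there is $H_0\ge1$, independent of $B$, such that
$$
\limsup_{X\to\infty}\int_{|\chi|\le Y/H_0}|\hat F(\chi)|^2d\chi\le\eps .
$$
\end{proposition}

\begin{proof}
Let $u_1$ be large, $u_{j+1}=u_j^3$ and $H_0=\exp(u_1^2)$. All integrals below are restricted to $|\chi|\le Y/H_0$. Let $J$ be the largest index with $u_J\le(\log M)^{1/4}$, so that $u_J>(\log M)^{1/12}$. For $j\le J$ let $I_j$ be the set of primes with $u_j<\log N\pp\le u_j^2$, and let $L_j=\sum_{\pp\in I_j}1/N\pp=\log u_j+O(1)$. For the $O(u_j^3)$ numbers $s\in u_j^{-1}\Z\cap[u_j-1,u_j^2]$ put
$$
P_{j,s}(\chi)=\sum_{\substack{\pp\in I_j\\ s<\log N\pp\le s+1/u_j}}\frac{f(\pp)\bar\chi(\pp)}{N\pp},\qquad
R_s(\chi)=\sum_\aaa\frac{F(\aaa)\bar\chi(\aaa)}{N\aaa}V\Big(\frac{e^sN\aaa}M\Big).
$$
Let $\omega_j(\aaa)$ and $\omega_j'(\aaa)$ count the $\pp\in I_j$ with $\pp|\aaa$ and with $\pp^2|\aaa$. The coefficients of $\hat F-L_j^{-1}\sum_sP_{j,s}R_s$ are supported on $N\aaa\asymp M$ and are
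$$
\ll\frac1M\Big(\Big|1-\frac{\omega_j(\aaa)}{L_j}\Big|+\frac{\omega'_j(\aaa)}{L_j}+\frac{\omega_j(\aaa)}{u_jL_j}\Big).
$$
The Tur\'an--Kubilius inequality and Lemma~\ref{lmv} give
\begin{equation}\label{etk}
\int\Big|\hat F-\frac1{L_j}\sum_sP_{j,s}R_s\Big|^2d\chi\ll\frac1{L_j},\qquad\text{where}\quad\sum_j\frac1{L_j}\ll\frac1{\log u_1}.
\end{equation}

Put $\alpha_j=(1-2^{-j})/40$. Let $\mathcal T_j$ be the set of $\chi$ for which $j$ is the least index such that $|P_{j,s}(\chi)|\le e^{-\alpha_js}$ for all $s$. Let $\EE$ be the set of $\chi$ with no such index $j\le J$. On $\mathcal T_j$ we use the $j$th approximation \eqref{etk}.

For $j=1$, Lemma~\ref{lmv} and the choice of $H_0$ give $\int|R_s|^2\ll1$. Hence
$$
\int_{\mathcal T_1}\Big|\sum_sP_{1,s}R_s\Big|^2d\chi\ll u_1^6e^{-u_1/40}.
$$

Let $j\ge2$ and $u=u_{j-1}$. Split $\mathcal T_j$ into $O(u^3)$ parts according to a value $s'$ with $|P_{j-1,s'}|>e^{-\alpha_{j-1}s'}$. Given $s$, put $l=\lceil s/s'\rceil$ and $M_1=Me^{ls'-s}\ge M$. The polynomial $P_{j-1,s'}^lR_s$ is supported on $M_1\ll N\aaa\ll e^lM_1$. Its coefficients are $O(l!\,d(\aaa)/N\aaa)$, where $d(\aaa)$ counts the divisors of $\aaa$ composed of primes with $s'<\log N\pp\le s'+1$. Since $\sum_{N\aaa\le x}d(\aaa)^2\ll x$, Lemma~\ref{lmv} gives $\int|P_{j-1,s'}^lR_s|^2\ll e^l\,l!^2$. The integral of $|P_{j,s}R_s|^2$ over our part of $\mathcal T_j$ is therefore
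$$
\ll\exp\big(-2\alpha_js+2\alpha_{j-1}(s+s')+O(l\log l)\big)
\le\exp\Big(-s\Big(\frac{2^{-j}}{20}-O\Big(\frac{\log u}u\Big)\Big)\Big)\le e^{-u}.
$$
Here we used $u-1\le s'\le u^2$ and $u^3-1\le s\le u^6$. Thus $\int_{\mathcal T_j}|\sum_sP_{j,s}R_s|^2\ll u^{21}e^{-u}$. For large $u_1$, the integral of $|\hat F|^2$ over all the $\mathcal T_j$ is at most $\eps$.

Finally, each $\chi\in\EE$ satisfies $|P_{J,s}(\chi)|>e^{-s/40}$ for some $s$. Put $l=\lceil(\log M)/s\rceil\ll(\log M)^{11/12}$. As before, $\int|P_{J,s}^l|^2\ll e^l\,l!^2=M^{o(1)}$. So $\EE$ has measure at most $M^{1/20+o(1)}$, and Lemma~\ref{lsparse} applies.
\end{proof}

\section{Short exponential sums}\label{s3}

\begin{proposition}\label{pexp}
Let $(F,f)$ be admissible and aperiodic, let $\cc$ be a fractional ideal, and let $\eps>0$. There is $H$ with the following property. For every $B\ge1$, all sufficiently large $X$, and $Y=BX$,
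$$
\Big|\sum_{m\in\cc}F(m\cc^{-1})\Theta(m)\psi(m)\Big|\le\eps Y^n
$$
for all $\Theta\in\Lip(Y,H)$ and all additive characters $\psi$ of $\cc$.
\end{proposition}

\begin{proof}
We first prove the same statement with $\psi$ replaced by the indicator of a coset of $\mm\cc$, where $\mm$ is fixed.

The class of $m$ modulo $\mm\cc$ is determined by $\gcd(m\cc^{-1},\mm)$ and $\langle m\rangle U_\mm$. So it suffices to bound the sum with these two data prescribed. We absorb the first condition into $F$ and write the second as $\langle m\rangle\in u_0U_\mm$.

Multiply $\Theta$ by a cutoff that vanishes near the coordinate subspaces $x_v=0$, and mollify it at scale $\sqrt H$. At a cost of $O((\eta+H^{-1/2})Y^n)$, we may then assume that $\Theta$ is supported where $\eta Y\le|x_v|\le2Y$ for all $v$, and that its derivatives of order $j$ are $O_j(H^{-j/2})$. For $c\in C_\mm$ put
$$
\Psi(c):=\sum_{x\in K_\infty^*:\ ([\cc]xu_0)^{-1}=c}\Theta(x).
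$$
There are $O_\eta(1)$ nonzero terms, since $\OO^*$ is discrete in $K_\infty^*$. For $c=[\aaa]$, the points $x$ in the sum are exactly the $m\in K^*$ with $m\cc^{-1}=\aaa$ and $\langle m\rangle\in u_0U_\mm$. So our sum is $\sum_\aaa F(\aaa)\Psi([\aaa])$.

In this sum $N\aaa/M$ lies in a compact interval depending on $\eta$ and $\cc$. Choose $V$ with $V(t)=t$ there. Writing $\Psi=\int\hat\Psi(\chi)\bar\chi\,d\chi$, we find that the sum equals
$$
M\int\hat\Psi(\chi)\hat F(\chi)\,d\chi .
$$
Plancherel's theorem, applied to $\Psi$ and to its invariant derivatives of order $n$, gives
$$
\int|\hat\Psi|^2d\chi\ll_\eta1,\qquad\int|\chi|^{2n}|\hat\Psi|^2d\chi\ll_\eta(Y/\sqrt H)^{2n}.
$$
By Proposition~\ref{pms}, the integral of $|\hat\Psi\hat F|$ over $|\chi|\le Y/H_0$ is at most $\eta$ for a suitable $H_0$. By Lemma~\ref{lmv}, its integral over $T<|\chi|\le2T$ is $O_\eta((Y/(T\sqrt H))^n(1+T/Y)^{n/2})$. These terms sum over dyadic $T\ge Y/H_0$ to $O_\eta((H_0/\sqrt H)^n)$. Choosing $\eta$, then $H_0$, then $H$, proves the statement for cosets.

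Now let $\psi$ be arbitrary. Choose a finite set $\mathcal S$ of generators $\pi$ of distinct principal prime ideals of norm greater than $w_0$, such that $L_0=\sum_\pi1/N\pi$ is large. After multiplication by units, $|\pi_v|\asymp N\pi^{1/n}$ for all $v$. By the Tur\'an--Kubilius inequality, the sum in the proposition equals
\begin{equation}\label{ekatai}
\frac1{L_0}\sum_{\pi\in\mathcal S}f(\pi)\sum_{m\in\cc}F(m\cc^{-1})\Theta(\pi m)\psi(\pi m)+O(L_0^{-1/2}Y^n).
\end{equation}
Put $C(\pi,\pi')=\sum_{m\in\cc}\Theta(\pi m)\bar\Theta(\pi'm)\psi((\pi-\pi')m)$.

Suppose that $|C(\pi,\pi')|\le Y^n/|\mathcal S|^2$ for all $\pi\ne\pi'$. There are $O(2^j)$ elements with $N\pi\asymp2^j$, and for them $m$ lies in a common set of $O(2^{-j}Y^n)$ points. By the Cauchy--Schwarz inequality in $m$, they contribute $O(2^{-j/2}Y^n)$ to the double sum. So \eqref{ekatai} is $O(L_0^{-1/2}Y^n)$, which is acceptable.

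Otherwise the inequality fails for some $\pi\ne\pi'$. Put $\delta=\pi-\pi'$. Translating $m$ by $e\in\cc$ in $C(\pi,\pi')$ gives $|\psi(\delta e)-1|\ll_{\mathcal S}|e|/H$. So on each coset of $\delta\cc$ the character $\psi$ has Lipschitz constant $O_{\mathcal S}(1/H)$, and it extends to a bounded function on $K_\infty$ with the same property. Absorb this extension into $\Theta$ and apply the first part of the proof with $\mm=\delta\OO$. Only finitely many $\delta$ occur.
\end{proof}

\section{Expansion of a divisibility graph}\label{s4}

Fix $h\ne0$, an ideal $\mm$, a small $\sigma>0$ and a number $w\ge N\mm$. Implied constants in this section may depend on these data, but not on the large parameter $R$. The notation $o(1)$ refers to $z\to\infty$ with $R$ fixed. Put $y=z^{R^4}$ and
$$
\PP=\{\pp:z<N\pp\le z^R\},\qquad\QQ=\{\rr\ \text{prime}:w<N\rr\le y\}\setminus\PP,
$$
$$
L=\sum_{\pp\in\PP}\frac1{N\pp}=\log R+o(1),\qquad Z=\prod_{\rr\in\QQ}\Big(1+\frac3{N\rr}\Big).
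$$
We consider ideals $\dd=\pp\qq$, where the \emph{colour} $\pp$ lies in $\PP$ and the \emph{padding} $\qq$ is a squarefree product of primes in $\QQ$. Write $\omega$ for the number of prime factors. These ideals carry the probability measure
$$
\nu(\pp\qq):=\frac{\nu_0(\qq)}{L\,N\pp},\qquad\nu_0(\qq):=\frac{3^{\omega(\qq)}}{Z\,N\qq}.
$$
Under $\nu_0$ the primes $\rr\in\QQ$ divide $\qq$ independently, with probabilities $3/(N\rr+3)$.

Let $\mathcal D$ be the set of $\dd$ with $N\dd\le y^{1/\sigma}$ and $\omega(\dd)\le(\log\log z)^2$. By Markov's inequality,
\begin{equation}\label{emass}
\nu(\mathcal D)\ge1-C\sigma-o(1),
\end{equation}
with $C$ depending only on $K$.

The norm one subgroup of $C_\mm$ is compact, so the classes $[\dd]$, $\dd\in\mathcal D$, are covered by $O(\log y)$ translates of any fixed neighbourhood of the identity. By \eqref{egamma} we can thus partition $\mathcal D$ into $J\ll\log y$ \emph{cells} $c$, and choose $\dd_c\in c$, so that each $\dd\in c$ has the form
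$$
\dd=\gamma_\dd\dd_c,\qquad\gamma_\dd\in K^*,\quad|\gamma_\dd-1|\le\sigma,\quad\gamma_\dd\equiv1\bmod\mm .
$$

Attach to the cell $c$ the lattice $\Lambda=\dd_c^{-1}\supset\OO$. For $m\in\Lambda$ write $\aaa|m$ if $m\in\aaa\Lambda$. Since $\dd\Lambda=\gamma_\dd\OO$, we have $\dd|\gamma_\dd h$. Let $\VV$ be the set of points of $\Lambda$ in a fixed bounded fundamental domain for $\OO$, so $|\VV|=N\dd_c$. Let $\VV^+$ be the set of points of $\Lambda$ in a fixed ball that contains $\VV$ and all the sets $\VV+\gamma_\dd h$. Then $|\VV^+|\ll|\VV|$.

Given coefficients $|\theta(\dd)|\le1$ and $x\in\Lambda$, put
$$
\Delta_c(x):=\frac1{|\VV|}\sup_{|\phi_1|,|\phi_2|\le1}\Big|\sum_{u\in\VV}\sum_{\dd=\pp\qq\in c}\theta(\dd)\nu(\dd)N\qq\,1_{\qq|x+u}\big(N\pp\,1_{\pp|x+u}-1\big)\phi_1(u)\phi_2(u+\gamma_\dd h)\Big|.
$$
This depends only on the residues of $x$ modulo $\rr\Lambda$ for $\rr\in\PP\cup\QQ$. From now on $x$ is random, with these residues independent and uniform.

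\begin{proposition}\label{pdec}
Uniformly in $\theta$ we have $\sum_c\E\,\Delta_c\ll L^{-1/500}+o(1)$.
\end{proposition}

We start by showing that a single colour rarely carries much of the weight at a point. For $m\in\Lambda$ put
$$
W_{c,\pp}(m)=\sum_{\qq:\ \pp\qq\in c,\ \pp\qq|m}\nu(\pp\qq)N(\pp\qq),\qquad W_c=\sum_\pp W_{c,\pp},\qquad\tau(m)=\frac{4^{\#\{\rr\in\QQ:\ \rr|m\}}}Z .
$$
In every cell, the primes $\rr$ divide $m=x+u$ independently with probabilities $1/N\rr$. So we may compute expectations for all cells on one probability space. In particular $\E W_c=\nu(c)$ and $\E\tau=1$.

\begin{lemma}\label{lcoll}
We have $\sum_c\sum_\pp\E(W_{c,\pp}^2/\tau)\ll1/(L\log y)$.
\end{lemma}

\begin{proof}
Given $m$, form a random ideal $\qq$ by including each prime of $\QQ$ that divides $m$ with probability $3/4$. Then $W_{c,\pp}=L^{-1}1_{\pp|m}\,\tau\Pr(\pp\qq\in c)$. If $\qq'$ is an independent copy of $\qq$, then
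\begin{align*}
\sum_c\Pr(\pp\qq\in c)^2&\le\Pr(|\log N\qq-\log N\qq'|\le1)\\
&\ll\int_{-1}^1\prod_{\rr\in\QQ,\ \rr|m}\Big(1-\frac38\big(1-\cos(t\log N\rr)\big)\Big)dt .
\end{align*}
The last step uses the Fej\'er kernel and the fact that the integrand is the characteristic function of $\log N\qq-\log N\qq'$. Multiplying by $\tau$ and averaging over $m$, we bound the sum in the lemma by a constant times
\begin{equation}\label{ecoll}
\frac1L\int_{-1}^1\prod_{\rr\in\QQ}\Big(1-\frac32\cdot\frac{1-\cos(t\log N\rr)}{N\rr+3}\Big)dt .
\end{equation}
By \eqref{emertens}, for $|t|\le1$ and $v\ge2$,
\begin{equation}\label{ecos}
\sum_{N\rr\le v}\frac{1-\cos(t\log N\rr)}{N\rr}=\log(1+|t|\log v)+O(1).
\end{equation}
Put $s=|t|\log y$. The primes of $\PP$ contribute
$$
\log\frac{1+s/R^3}{1+s/R^4}+O(1)\le\frac14\log(1+s)+O(1),
$$
as one sees by treating $s\le R^4$ and $s>R^4$ separately. So the primes of $\QQ$ contribute at least $\frac34\log(1+s)-O(1)$. The integrand in \eqref{ecoll} is therefore $O((1+|t|\log y)^{-9/8})$.
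\end{proof}

Now fix a cell $c$. A \emph{walk} is a sequence $u_0,\dots,u_j\in\Lambda$ together with ideals $\dd_1,\dots,\dd_j\in c$ such that
$$
u_i-u_{i-1}=\pm\gamma_{\dd_i}h\ \ \text{and}\ \ \dd_i|x+u_{i-1}.
$$
Then also $\dd_i|x+u_i$, so walks can be reversed. The colour of the step $u_i-u_{i-1}$ is that of $\dd_i$. Let $\ell$ be a multiple of $100$ with $\ell\sim(\log z)^{3/4}$.

Call $u\in\Lambda$ \emph{regular} if the following holds for every walk of length at most $2\ell$ starting at $u$, and every colour $\pp$ that occurs in it. If the sum of some set of its steps, none of colour $\pp$, is divisible by $\pp$, then this sum is zero.

\begin{lemma}\label{lwalk}
There is an integer $r$, independent of $z$ and $c$, such that for large $z$:
\begin{enumerate}
\item[(i)] any given $u$ is regular with probability at least $1-z^{-1/2}$;
\item[(ii)] with probability at least $1-z^{-1/2}$, for any two walks in $\VV^+$ of length at most $\ell$ with no common vertex, fewer than $r^2$ colours occur exactly once in each of them.
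\end{enumerate}
\end{lemma}

\begin{proof}
In both parts we take a union bound over lists of at most $2\ell$ steps. Such a list is specified by its length, its signs, its paddings $\qq_i$, the partition of its steps by colour, and the distinct colours themselves. For given starting points, the required divisibilities hold with probability at most
$$
\frac1{N(\operatorname{lcm}_i\qq_i)}\prod_{\text{distinct colours}}\frac1{N\pp}.
$$
Put $\omega_0=(\log\log z)^2$. A given least common multiple arises from at most $(2\ell\omega_0+1)^{2\ell\omega_0}=z^{o(1)}$ lists of paddings, and the reciprocal norms of the possible least common multiples sum to $O(\log y)$. There are $z^{o(1)}$ choices of length, signs, partition and marked steps. Summing over an unrestricted colour gives a factor $L$, and $L^{2\ell}=z^{o(1)}$.

Suppose, on the other hand, that a colour must divide a nonzero $\lambda\in\Lambda$, with $|\lambda|\ll\ell$, that is determined by earlier choices. The ideal $\lambda\Lambda^{-1}$ has norm $O(\ell^ny^{1/\sigma})$, hence $O(\log y)$ prime factors. So the sum over this colour gives a factor of only $z^{-1+o(1)}$.

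If $u$ is not regular, choose the offending colour $\pp$ last. It divides a nonzero sum of steps of other colours, and that sum is already determined. The total probability is at most $z^{-1+o(1)}$, which proves (i).

For (ii), choose $r$ with $|\VV^+|^2\le z^{r-1}$, and suppose two disjoint walks have $r^2$ such colours. By the Erd\H os--Szekeres theorem, after reversing one walk if necessary, some $r$ of them, say $\pp_1,\dots,\pp_r$, occur in the same order in both. Choose the two starting points and all other data first, and then $\pp_1,\dots,\pp_r$ in turn. When $\pp_i$ is chosen, the vertices $u$ and $u'$ at which its two steps begin are already determined. They are distinct, and $\pp_i|u-u'$. So the total probability is at most $|\VV^+|^2z^{-r+o(1)}$.
\end{proof}

Call a colour \emph{active} at time $t$ of a walk if the steps of that colour among the first $t$ have nonzero sum.

\begin{lemma}\label{lactive}
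Consider a walk of length at most $2\ell$ that starts at a regular point. At each time $t$, at most one active colour divides $x+u_t$. If $u_t=u_0$, then at most one colour is active.
\end{lemma}

\begin{proof}
Let $\pp\ne\pp'$ be colours of the walk, and suppose $\pp$ divides $x+u_a$ and $x+u_t$, where $a\le t$. We claim that the steps of colour $\pp'$ between times $a$ and $t$ sum to zero. Indeed, the steps in this range whose colour is not $\pp$ have a sum divisible by $\pp$, so this sum is zero by regularity. Hence the steps whose colour is neither $\pp$ nor $\pp'$ have a sum divisible by $\pp'$, and this sum is zero as well. Subtracting proves the claim.

Suppose two active colours $\pp,\pp'$ divide $x+u_t$. Let $a$ be the first time at which one of them, say $\pp$, divides $x+u_a$. None of the first $a$ steps has colour $\pp'$. By the claim $\pp'$ is not active at time $t$, a contradiction. For the last assertion, apply the claim with $a=0$ and $\pp$ the colour of the first step.
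\end{proof}

\begin{proof}[Proof of Proposition~\ref{pdec}]
For each $u\in\VV$ and each $\dd\in c$ with $\dd|x+u$, draw a directed edge $e$ from $e^-=u$ to $e^+=u+\gamma_\dd h$. Give it the weight $a_e=\nu(\dd)N\dd$, the coefficient $\theta_e=\theta(\dd)$, and the colour $\pp(e)$ of $\dd$.

Condition on the residues of $x$ at the primes of $\QQ$. The contributions of the different colours to the sum defining $\Delta_c$ are then independent and centred. Let $\eps_\pp$, $\pp\in\PP$, be independent uniform signs. Comparison with an independent copy of the residues at $\PP$ gives the symmetrization inequality (see~\cite[Lemma~6.3]{LT})
\begin{equation}\label{esym}
\E\Delta_c\le\frac2{|\VV|}\,\E\sup_{|\phi_1|,|\phi_2|\le1}\Big|\sum_e\eps_{\pp(e)}\theta_ea_e\phi_1(e^-)\phi_2(e^+)\Big|.
\end{equation}
In this sum we may delete any edges at the cost of their total weight.

Put $\kappa=L^{-1/2}$ and $\mu(u)=W_c(x+u)+\tau(x+u)/J$. The edges of colour $\pp$ that leave $u$ have total weight at most $W_{c,\pp}(x+u)$, and so do those that enter $u$. Delete all of them if $W_{c,\pp}(x+u)>\kappa\mu(u)$. In that case $W_{c,\pp}\le(J/\kappa)W_{c,\pp}^2/\tau$. By Lemma~\ref{lcoll}, the cost in \eqref{esym}, summed over $c$, is $O(1/(\kappa L))=O(L^{-1/2})$.

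Next delete all edges at irregular vertices, and delete every edge if the event in Lemma~\ref{lwalk}(ii) fails. Since $W_c(m)\le\tau(m)L^{-1}\#\{\pp\in\PP:\pp|m\}$, we have $\E W_c^2\ll(\log y)^{15}$. By the Cauchy--Schwarz inequality the cost, summed over $c$, is $O(J(\log y)^8z^{-1/4})=o(1)$.

Now fix $x$. Let $\mathsf A$ be the matrix on $\VV^+$ in which each remaining edge $e$ gives the entry $\eps_{\pp(e)}\theta_ea_e(\mu(e^-)\mu(e^+))^{-1/2}$ at $(e^-,e^+)$. What is left of the supremum in \eqref{esym} is at most $\|\mathsf A\|\sum_{u\in\VV^+}\mu(u)$. Moreover,
$$
\sum_c\frac1{|\VV|}\,\E\sum_{u\in\VV^+}\mu(u)\ll\sum_c\Big(\nu(c)+\frac1J\Big)\le2 .
$$
So it suffices to prove, for every $x$, that
\begin{equation}\label{enorm}
\E_\eps\|\mathsf A\|\ll\kappa^{1/250}.
\end{equation}

We use the trace method for random signs, as in~\cite{BL}. Let $b=\lceil(\log z)^{1/2}\rceil$ and $k=b\ell$. Consider the random walk that follows the remaining edges alternately forwards and backwards. From $u$ it takes each available edge $e$ with probability $a_e/\mu(u)$, and with the leftover probability it stops. At each step, any specified colour has probability at most $\kappa$. When we expand the trace and average over the signs, only walks in which every colour occurs an even number of times remain. Hence
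\begin{equation}\label{etrace}
\E_\eps\|\mathsf A\|^k\le\E_\eps\operatorname{tr}(\mathsf A\mathsf A^*)^{k/2}
\le\sum_{u\in\VV^+}\Pr\nolimits_u(\text{$k$ steps are made, with at most $k/2$ colours}).
\end{equation}

Split the $k$ steps into $b$ blocks of length $\ell$. Consider one block, conditionally on the past. Count active colours from the start of the block, and call a step \emph{slow} if its colour is active just before it is made. By Lemma~\ref{lactive}, each step is slow with conditional probability at most $\kappa$. So there are more than $\ell/100$ slow steps with probability at most $2^\ell\kappa^{\ell/100}$. A slow step lowers the number of active colours by at most one, and any other step raises it by one. Therefore a completed block with at most $\ell/100$ slow steps uses at least $0.98\ell$ colours, and at least $0.96\ell$ of them occur exactly once in it.

Next let $v$ be a vertex and $\ell/20\le j\le\ell$. We claim that the walk is at $v$ after $j$ steps of the block with probability at most $2^\ell\kappa^{\ell/100}$. If the probability is positive, then $v$ is regular, and we can fix a walk of length $j$ from $v$ to the start of the block. Prefix it to the block, and now count active colours from $v$. Again each step is slow with probability at most $\kappa$. On returning to $v$ at most one colour is active, by Lemma~\ref{lactive}. So at least $(j-1)/2\ge\ell/100$ of the $j$ steps are slow, which proves the claim.

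The \emph{tail} of a block is the walk formed by its last $0.95\ell$ steps. Call a completed block \emph{good} if it has at most $\ell/100$ slow steps, counted from its own start, and its tail avoids all vertices visited in earlier blocks. For large $z$, a block is completed and not good with conditional probability at most
$$
(1+k\ell)\,2^\ell\kappa^{\ell/100}\le(3\kappa^{1/100})^\ell .
$$
The tails of good blocks have no common vertices, and each has at least $0.91\ell$ colours that occur exactly once in it. By Lemma~\ref{lwalk}(ii), a walk with at least $0.6b$ good blocks uses at least
$$
0.546k-b^2r^2>k/2
$$
colours. Thus in \eqref{etrace} at least $0.4b$ blocks are not good. For large $R$ this gives
$$
\E_\eps\|\mathsf A\|^k\le|\VV^+|\,2^b\,(3\kappa^{1/100})^{0.4k}.
$$
Since $k\sim(\log z)^{5/4}$, we have $|\VV^+|^{1/k}\to1$, and \eqref{enorm} follows.
\end{proof}

\section{Correlations in number fields}\label{s5}

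\begin{proof}[Proof of Theorem~\ref{tmain3} for number fields]
Denote the sum by $S$, and suppose that $|S|\ge\delta X^n$ along a sequence of $X$ and $\Phi$. We use the construction of Section~\ref{s4}, with $w$ larger than the constants $w_0$ of both pairs. The parameters are chosen in the order $(\sigma,w)$, $R$, $z$, $X$. Unless indicated, implied constants do not depend on them.

First we check that $f(\dd)g(\dd)$ is not too small on average. By admissibility, $|F(\beta)|$ is at most the product of $|f(\rr)|$ over the primes $\rr\in\PP\cup\QQ$ that divide $\beta$ exactly once. Averaging over $\beta$ gives
$$
\delta\ll\exp\Big(-\frac12\sum_{\rr\in\PP\cup\QQ}\frac{1-|f(\rr)|}{N\rr}\Big).
$$
The same holds for $g$, so $\sum_{\rr\in\PP\cup\QQ}(1-|fg(\rr)|)/N\rr\ll_\delta1$. For large $R$ it follows that
\begin{equation}\label{elower}
\sum_\dd\nu(\dd)|fg(\dd)|=\frac1L\sum_{\pp\in\PP}\frac{|fg(\pp)|}{N\pp}\prod_{\rr\in\QQ}\Big(1-\frac{3(1-|fg(\rr)|)}{N\rr+3}\Big)\gg_\delta1 .
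\end{equation}
Choose $\theta(\dd)$ of modulus one with $\theta(\dd)fg(\dd)=|fg(\dd)|$.

For a cell $c$ and $m\in\Lambda=\dd_c^{-1}$ put
$$
\phi_1(m)=F(m\dd_c)\Phi(m)1_{m\in\beta_0+\mm\Lambda},\qquad\phi_2(m)=G(m\dd_c)1_{|m|\le2BX}.
$$
We will compare the two sums
\begin{align*}
S_1&=\sum_c\sum_{\dd\in c}\theta(\dd)\nu(\dd)\frac{N\dd}{N\dd_c}\sum_{m\in\dd\Lambda}\phi_1(m)\phi_2(m+\gamma_\dd h),\\
S_2&=\sum_c\sum_{\dd=\pp\qq\in c}\theta(\dd)\nu(\dd)\frac{N\qq}{N\dd_c}\sum_{m\in\qq\Lambda}\phi_1(m)\phi_2(m+\gamma_\dd h).
\end{align*}

In $S_1$ write $m=\gamma_\dd\beta$ with $\beta\in\OO$. Then $m\dd_c=\beta\dd$ and $(m+\gamma_\dd h)\dd_c=(\beta+h)\dd$. Since $\gamma_\dd\equiv1\bmod\mm$, the condition $m\in\beta_0+\mm\Lambda$ becomes $\beta\in\beta_0+\mm$. Also $\Phi(m)=\Phi(\beta)+O(\sigma)$ and $N\dd/N\dd_c=1+O(\sigma)$. The ideal $\dd$ is prime to $\beta(\beta+h)$ for all but $O(X^n\sum_{\rr|\dd}1/N\rr)$ of the relevant $\beta$, and the $\nu$-mean of $\sum_{\rr|\dd}1/N\rr$ is $O(1/w)$. So by \eqref{emass} and \eqref{elower}, for large $z$,
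\begin{equation}\label{eS1}
|S_1|\ge\big(\delta'-O(\sigma+1/w)\big)X^n,
\end{equation}
where $\delta'>0$ does not depend on the parameters.

In $S_1-S_2$ write $m=x+u$ and average over $u\in\VV$. As $\Delta_c$ is periodic and nonnegative, Proposition~\ref{pdec} gives, for large $z$ and $X$,
\begin{equation}\label{eS12}
|S_1-S_2|\le\sum_c\frac1{N\dd_c}\sum_{x\in\Lambda,\ |x|\le2BX}\Delta_c(x)\ll X^n\sum_c\E\Delta_c\ll_{\sigma,w}L^{-1/500}X^n .
\end{equation}

It remains to bound $S_2$. Fix $c$ and $\qq$, and let $\pp$ range over the colours with $\pp\qq\in c$, assuming there are any. These have norm $\asymp P:=N\dd_c/N\qq$, so $P\gg z$ and there are $O(P/\log P)$ of them. Put $H=P^{1/n}$. Choose $\xi\in K^*$ such that $\cc=\xi\qq\Lambda$ belongs to a fixed set of representatives of the ideal classes. After multiplication by a unit, $|\xi_v|\asymp H$ for all $v$. The elements $s_\pp=\xi\gamma_{\pp\qq}$ satisfy
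$$
s_\pp\OO=\pp\cc,\qquad|s_\pp|\ll H .
$$

Replace the variable $m\in\qq\Lambda$ by $m/\xi$ with $m\in\cc$. The argument of $F$ becomes $\qq\cdot m\cc^{-1}$. As in $S_1$, we may extract the factor $f(\qq)$ at a total cost of $O(X^n/w)$. Therefore
\begin{equation}\label{eS2}
|S_2|\le O(X^n/w)+\sum_c\sum_\qq\frac{\nu_0(\qq)}{LP^2}|I_{c,\qq}|,\qquad
I_{c,\qq}=\sum_\pp t_\pp\sum_{m\in\cc}\phi(m)\phi'(m+s_\pp h).
\end{equation}
Here $t_\pp=\theta(\pp\qq)P/N\pp\ll1$ and $\phi'(m)=\phi_2(m/\xi)$, while $\phi(m)$ is $F(m\cc^{-1})\Phi(m/\xi)$ times the indicator of a coset of $\mm\cc$. Both $\phi$ and $\phi'$ have squared $\ell^2$-norm $O(PX^n)$.

Let $d\psi$ be the Haar probability measure on the dual group of $\cc$. Put $\hat\phi(\psi)=\sum_m\phi(m)\psi(m)$ and $E(\psi)=\sum_\pp t_\pp\psi(s_\pp h)$. Then
$$
I_{c,\qq}=\int\hat\phi(\psi)\hat\phi'(\bar\psi)E(\psi)\,d\psi,\qquad
\int|E|^4d\psi\ll\frac{P^3}{(\log P)^4}.
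$$
To see the last bound, count the triples $s_1,s_2,s_3\in\cc$ of size $O(H)$ such that none of $s_1$, $s_2$, $s_3$, $s_1+s_2-s_3$ lies in $\rr\cc$ for a prime $\rr$ of norm at most $H^{1/10}$. Each $\rr$ excludes a proportion $4/N\rr+O(N\rr^{-2})$ of the triples, and the upper bound sieve gives the estimate.

Fix a small $\eps>0$, and let $\Xi$ be the set where $|E|>\eps P/\log P$. By Parseval's identity, the complement of $\Xi$ contributes $O(\eps P^2X^n/\log P)$ to $I_{c,\qq}$. Choose $C\ge1$ with $|s_\pp h|\le CH$, and put
$$
\mathcal N=\{\psi:|\psi(m)-1|\le\eps^2\ \text{for all}\ m\in\cc\ \text{with}\ |m|\le CH\}.
$$
This set has measure $\gg_\eps1/P$. For $\psi\in\Xi$ we have $|E|>\eps P/(2\log P)$ on $\psi\mathcal N$. By the fourth moment bound, a maximal disjoint family of such translates has $O_\eps(1)$ members $\psi_i\mathcal N$. The sets $\psi_i\mathcal N\mathcal N^{-1}$ then cover $\Xi$.

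Let $k_H(x)=H^{-n}\max(1-|x|/H,0)$. The Fourier transform of its restriction to $\cc$ is $\gg1$ in modulus on $\mathcal N\mathcal N^{-1}$. So with $\phi_i^*=(\phi\psi_i)*k_H$,
$$
\int_{\psi_i\mathcal N\mathcal N^{-1}}|\hat\phi|^2d\psi\ll\|\phi_i^*\|_2^2=\sum_{m\in\cc}\phi(m)\psi_i(m)\Theta_i(m),\qquad
\Theta_i(x)=\sum_{m'\in\cc}\overline{\phi_i^*(m')}\,k_H(m'-x).
$$
The function $\Theta_i(x)\Phi(x/\xi)$ is a bounded multiple of an element of $\Lip(C'HX,H)$, with $C'$ constant. The indicator of a coset of $\mm\cc$ is an average of additive characters with coefficients of modulus one. By Proposition~\ref{pexp}, the last sum is therefore at most $\eps_1PX^n$, for any given $\eps_1>0$, once $z$ and then $X$ are large. Here we use that only finitely many pairs $(c,\qq)$ occur for each $z$.

Take $\eps_1$ small in terms of $\eps$. The Cauchy--Schwarz inequality on $\Xi$ then gives $I_{c,\qq}\ll\eps P^2X^n/\log P$. Since $J\ll_\sigma R^4\log z$, it follows from \eqref{eS2} that
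\begin{equation}\label{eS2b}
|S_2|\le O(X^n/w)+O_\sigma(\eps R^4X^n).
\end{equation}

Now choose $\sigma$ small and $w$ large in terms of $\delta'$, then $R$ large, then $\eps$ small, then $z$ large, and finally $X$ large. The estimates \eqref{eS1}, \eqref{eS12} and \eqref{eS2b} contradict each other.
\end{proof}

\section{Function fields}\label{sf}

Let $K$ be a function field with constant field $\F_q$. Only case (a) of Theorem~\ref{tmain3} arises, so Lemma~\ref{lweyl} is not needed.

For large $j$ the number of ideals of norm $q^j$ is a constant times $q^j$, and the number of primes of norm $q^j$ is $q^j/j+O(q^{j/2})$. The principal primes have positive Dirichlet density. For these facts and the $L$-functions of $K$, see~\cite{Ro}. They give the estimates of Chebyshev and Mertens, \eqref{emertens}, and the Tur\'an--Kubilius inequality. We never needed norms to be well distributed in short intervals, because all sums in Section~\ref{s2} carry a Lipschitz weight.

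Since $N(\alpha\OO)=|\alpha|$, no adjustment by units is required. The map $K_\infty^*\to C_\mm$ is open, with finite kernel and cokernel. The proof in Sections~\ref{s2}--\ref{s5} applies with the following changes.

\smallskip

(1) In Lemma~\ref{lmv}, take for $\mathcal U$ the image of the subgroup $\{|x-1|<1/T\}$. Every $\chi$ with $|\chi|\le T$ is trivial on it.

\smallskip

(2) The cosets $\{\chi N^{it}\}$ are circles of length $t_1=2\pi/\log q$, and $L(s,N^{it})$ has simple poles at all the points $1+i(t+jt_1)$, $j\in\Z$. In the proof of \eqref{esieve}, each residue carries the same factor $\sum\lambda_\ee/N\ee$. So $(1+t^2)^{-1}$ is replaced by $\sum_j(1+(t+jt_1)^2)^{-1}$, whose integral over the circle is bounded. The error term is unchanged, since the conductor of $\chi$ has norm $O(|\chi|)$ and the convexity bound follows from the functional equation. The bound for the integral of $|E|^{3/2}$ used only that the poles are simple.

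\smallskip

(3) In the first part of the proof of Proposition~\ref{pexp}, cut off by the indicator of $|x|>\eta Y$, and mollify by averaging over balls of radius $\sqrt H$. Then $\Psi$ is invariant under $\{|x-1|<\sqrt H/Y\}$. So $\hat\Psi$ vanishes for $|\chi|>Y/\sqrt H$, and there is no tail to estimate once $H\ge H_0^2$.

\smallskip

(4) In Lemma~\ref{lcoll}, integrate over $|t|\le\min(1,t_1/2)$. In this range \eqref{ecos} holds.

\smallskip

(5) In Section~\ref{s5}, the set $\mathcal N$ contains the annihilator of the group $\{m\in\cc:|m|\le CH\}$, which has $O(P)$ elements. So $\mathcal N$ again has measure $\gg1/P$.

\smallskip

This completes the proof of Theorem~\ref{tmain3}, and hence of Theorem~\ref{tmain1}, for all global fields.

\section{Remarks}\label{sr}

\subsection{}
Let $K$ be a number field, and suppose $f(\pp)=-1$ at all primes of degree one. Then \eqref{enp} holds. Indeed, $D(1,\chi^2;X)\le4D(f,\chi;X)+O(1)$. So if $D(f,\chi;X)$ were bounded along a sequence with $|\chi|\ll X$, then $|\chi|$ would be bounded by Lemma~\ref{lweyl}. But for such $\chi$, \eqref{emertens} and the nonvanishing of $L(s,\chi)$ on $\re s=1$ give $D(f,\chi;X)\ge\log\log X-O(1)$. Thus Theorem~\ref{tmain1} applies to the M\"obius function of $K$, and to the Liouville function of the norm, against any multiplicative $g$ with $|g|\le1$.

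\subsection{}
Characters of growing size cannot be left out of \eqref{enp}. If $\chi$ is a Hecke character modulo $(1)$ with $|\chi|=o(X)$, then \eqref{eclass} shows that $\chi(\alpha\OO)\bar\chi((\alpha+h)\OO)$ is the value of $\chi$ at $1+h/\alpha\in K_\infty^*$. This is $1+o(1)$ for almost all $|\alpha|\le X$. Over $\Z[i]$, for instance, all the angular characters $(\alpha/|\alpha|)^{4k}$ with $k=o(X)$ are obstructions.

\subsection{}
We have not obtained a rate of convergence, since the graph is fixed before $X$ tends to infinity. The proof is also limited to two points. The symmetrization \eqref{esym} works for any number of shifts, but the step that follows it bounds a bilinear form by a matrix norm.

\begin{thebibliography}{99}

\bibitem{BL} Y. Bilu and N. Linial, \emph{Lifts, discrepancy and nearly optimal spectral gap}, Combinatorica \textbf{26} (2006), 495--519.

\bibitem{DLMS} S. Donoso, A. N. Le, J. Moreira and W. Sun, \emph{Averages of completely multiplicative functions over the Gaussian integers -- a dynamical approach}, Trans. Amer. Math. Soc. \textbf{377} (2024); arXiv:2309.07249.

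\bibitem{El} P. D. T. A. Elliott, \emph{On the correlation of multiplicative functions}, Notas Soc. Mat. Chile \textbf{11} (1992), 1--11.

\bibitem{EP} P. Erd\H os and C. Pomerance, \emph{On the largest prime factors of $n$ and $n+1$}, Aequationes Math. \textbf{17} (1978), 311--321.

\bibitem{Fr} J. B. Friedlander, \emph{On the number of ideals free from large prime divisors}, J. Reine Angew. Math. \textbf{255} (1972), 1--7.

\bibitem{Ha} G. Hal\'asz, \emph{\"Uber die Mittelwerte multiplikativer zahlentheoretischer Funktionen}, Acta Math. Acad. Sci. Hungar. \textbf{19} (1968), 365--403.

\bibitem{HR} H. A. Helfgott and M. Radziwi\l\l, \emph{Expansion, divisibility and parity}, arXiv:2103.06853.

\bibitem{IK} H. Iwaniec and E. Kowalski, \emph{Analytic number theory}, Amer. Math. Soc., 2004.

\bibitem{Ka} I. K\'atai, \emph{A remark on a theorem of H. Daboussi}, Acta Math. Hungar. \textbf{47} (1986), 223--225.

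\bibitem{KMT} O. Klurman, A. P. Mangerel and J. Ter\"av\"ainen, \emph{Correlations of multiplicative functions in function fields}, Mathematika \textbf{69} (2023); arXiv:2009.13497.

\bibitem{Ku} J. Ku\'s, \emph{Hal\'asz theorems for Gaussian ideals in sectors and short intervals}, arXiv:2605.19105.

\bibitem{LN} J. C. Lagarias and S. Neshveyev, \emph{Ergodicity of the action of $K^*$ on $\mathbb A_K$}, Int. Math. Res. Not. (2014).

\bibitem{LT} M. Ledoux and M. Talagrand, \emph{Probability in Banach spaces}, Springer, 1991.

\bibitem{Li} J. D. Lichtman, \emph{Improved bounds for the binary Chowla conjecture}, arXiv:2611.28392.

\bibitem{MR} K. Matom\"aki and M. Radziwi\l\l, \emph{Multiplicative functions in short intervals}, Ann. of Math. \textbf{183} (2016), 1015--1056.

\bibitem{MRT} K. Matom\"aki, M. Radziwi\l\l\ and T. Tao, \emph{An averaged form of Chowla's conjecture}, Algebra Number Theory \textbf{9} (2015), 2167--2196.

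\bibitem{Mo} H. L. Montgomery, \emph{Ten lectures on the interface between analytic number theory and harmonic analysis}, Amer. Math. Soc., 1994.

\bibitem{O1} OpenAI, \emph{Ordinary two-point correlations of multiplicative functions}, preprint, September 2026, github.com/openai/math.

\bibitem{O2} OpenAI, \emph{The joint Dickman law for consecutive integers}, preprint, September 2026, github.com/openai/math.

\bibitem{Pi} C. Pilatte, \emph{Improved bounds for the two-point logarithmic Chowla conjecture}, arXiv:2310.19357.

\bibitem{Ro} M. Rosen, \emph{Number theory in function fields}, Springer, 2002.

\bibitem{SS} W. Sawin and M. Shusterman, \emph{On the Chowla and twin primes conjectures over $\F_q[T]$}, Ann. of Math. \textbf{196} (2022), 457--506.

\bibitem{Tao} T. Tao, \emph{The logarithmically averaged Chowla and Elliott conjectures for two-point correlations}, Forum Math. Pi \textbf{4} (2016), e8.

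\bibitem{Te} J. Ter\"av\"ainen, \emph{On binary correlations of multiplicative functions}, Forum Math. Sigma \textbf{6} (2018), e10.

\bibitem{Ti} E. C. Titchmarsh, \emph{The theory of the Riemann zeta-function}, 2nd ed., Oxford University Press, 1986.

\end{thebibliography}

\end{document}
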